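# The noncommutative Borsuk–Ulam conjecture for finite quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite quantum groups satisfy the noncommutative Borsuk–Ulam conjecture of Baum, Dąbrowski and Hajac: they are exactly those with a character other than the counit. Every other finite quantum group, for example the dual of $A_5$, acts freely on a contractible unital C\*-algebra. We also prove the revised type II conjecture of Dąbrowski, Hajac and Neshveyev for all compact matrix quantum groups.

## 1. Introduction

All C\*-algebras are nonzero and unital, homomorphisms are unital \*-homomorphisms, and tensor products are minimal. A *character* is a homomorphism to $\mathbb C$.

An *action* of a compact quantum group $(H,\Delta)$ on $A$ is an injective coassociative homomorphism $\delta:A\to A\otimes H$ such that $\delta(A)(1\otimes H)$ has dense span. It is *free* if $(A\otimes1)\delta(A)$ has dense span. The *equivariant join* is
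$$A\circledast H=\{f\in C([0,1],A\otimes H): f(0)\in 1\otimes H,\ f(1)\in\delta(A)\},$$
with the action $\mathrm{id}\otimes\Delta$. We call $A$ *contractible* if there is a point-norm continuous path of endomorphisms $\gamma_t$ with $\gamma_1=\mathrm{id}$ and $\gamma_0(A)=\mathbb C1$.

Let a nontrivial compact quantum group $H$ act freely on $A$.

**Type I conjecture** [BDH, Conjecture 2.3]. There is no equivariant homomorphism $A\to A\circledast H$.

**Revised type II conjecture** [DHN, Conjecture 3.1]. If $A$ has a character, there is no equivariant homomorphism $H\to A\circledast H$.

For the antipodal action on a sphere, type I is the Borsuk–Ulam theorem.

### Previous results

- Passer [P] proved type I for compact groups with nontrivial torsion. Dąbrowski, Hajac and Neshveyev [DHN, Theorem 2.2] extended it to every $H$ having a character, other than the counit, of finite order under convolution.
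- Gardella, Hajac, Tobolski and Wu [GHTW] proved type I when a nontrivial classical subgroup acts with finite local-triviality dimension.
- In October 2026, Chirvasitu and A. Dąbrowski [CD] disproved type I in general. Among nontrivial compact abelian groups it fails exactly for the torsion-free profinite ones. Their construction shifts along an infinite tower of finite quotients of the group. It does not apply to finite quantum groups or, more generally, to compact matrix quantum groups.
- For finite quantum groups whose only character is the counit, type I was known for $A=H$ [DHN, §2.2]. Chirvasitu and Passer [CP2, §3] showed that no well-behaved numerical index can prove it for $H=C^*(\Gamma)$ with $\Gamma$ finite and perfect. They did so by constructing one free action that maps equivariantly to every iterated join of $H$. They left the conjecture open for these $H$.
- Type II is false without the character hypothesis [CP1]. The revised version was known when $H$ has a nontrivial torsion character or a representation with nonzero $K_1$-class, and it follows for finite $H$ from the case $A=H$ [DHN].

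### New results

A finite quantum group is one with $\dim H<\infty$. We write $\varepsilon$ for the counit.

**Theorem A.** *For a finite quantum group $H$, the following are equivalent.*

1. *The counit is the only character of $H$.*
2. *$H$ acts freely on a separable, residually finite-dimensional, contractible C\*-algebra.*
3. *$H$ acts freely on a separable C\*-algebra $A$ that is equivariantly isomorphic to $A\circledast H$.*
4. *$H$ acts freely on a C\*-algebra $A$ admitting an equivariant homomorphism $A\to A\circledast H$.*

The implication (4)⇒(1) is the theorem of [DHN] quoted above. The main new implication is (1)⇒(2). Together they decide type I for every finite quantum group. In particular, a finite group has a saturated grading on a contractible C\*-algebra if and only if it is perfect, and type I fails for the 60-dimensional algebra $C^*(A_5)$.

**Corollary B.** *If a nontrivial discrete group $\Gamma$ is generated by finite perfect subgroups, then $C^*(\Gamma)$ acts freely on a contractible C\*-algebra, so type I fails for it. This includes $SL_n(\mathbb Z)$ for $n\ge5$.*

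**Theorem C.** *The revised type II conjecture holds for every compact matrix quantum group, in every completion. In particular, the C\*-algebra of a nontrivial compact matrix quantum group is never contractible.*

We do not decide type I for all infinite-dimensional $H$, or type II beyond matrix quantum groups.

### Method

Hajac, Nest, Pask, Sims and Zieliński [HNPSZ] describe spheres in max-norm coordinates and quantize them as multipullbacks of tensor products. They gauge the action on each piece to the rightmost tensor factor, and they prove freeness by an explicit strong connection.

Our construction resembles this scheme, with tensor powers of $H$ as the pieces, in all dimensions at once. Max-norm coordinates make the resulting algebra visibly contractible (§3). The difficulty is freeness. The usual strong connection needs more terms as the dimension grows, whereas we need a bounded number of uniformly continuous terms. We obtain them by integrating matrix Brownian motions along the level sets of the coordinates (§§4–5). This works because, under (1), the new matrix blocks over an $m$-dimensional piece have size at least $2^m$.

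## 2. Two elementary facts

If $H$ is finite-dimensional, every coassociative homomorphism $\delta:A\to A\otimes H$ with $(\mathrm{id}\otimes\varepsilon)\delta=\mathrm{id}$ is an action. The density condition follows from the antipode identity.

A *unitary corepresentation* is a unitary $U\in M_n(H)$ with $\Delta(U_{ab})=\sum_cU_{ac}\otimes U_{cb}$. Given $U$, call a matrix $X\in M_{p\times n}(A)$ *covariant* if
$$\delta(X_{ab})=\sum_cX_{ac}\otimes U_{cb}.$$
Maps are applied to matrices entrywise.

**Lemma 2.1.** *Let $H$ act on $A$.*

(a) *If $A$ is contractible, there is an injective equivariant homomorphism $A\to A\circledast H$.*

(b) *Suppose the entries of $U$ span $H$. If there is a covariant $X$ with $X^*X$ invertible, the action is free.*

*Proof.* (a) As in [DHN], put $\varphi(a)(t)=(\gamma_t\otimes\mathrm{id})\delta(a)$. This is equivariant by coassociativity. Moreover $\varphi(a)(0)\in1\otimes H$ and $\varphi(a)(1)=\delta(a)$.

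(b) Put $Z=(X^*X)^{-1}X^*$. Then $\sum_c(Z_{ac}\otimes1)\delta(X_{cb})=1\otimes U_{ab}$. ∎

## 3. A contractible multipullback

In this section $H$ is any finite quantum group. Put $[m]=\{0,\dots,m\}$ and $B_m=H^{\otimes(m+1)}$. Number the tensor legs $1,\dots,m+1$, and let $H$ act by $\Delta$ on the last leg. For $j\in[m]$ define
$$u_j:H\to B_m,\qquad u_j(a)=1^{\otimes j}\otimes\Delta^{(m-j)}(a),$$
where $\Delta^{(l)}:H\to H^{\otimes(l+1)}$ is the iterated coproduct. The images of the $u_j$ generate $B_m$. This follows by downward induction on $j$, since $\Delta(H)(1\otimes H)$ spans $H\otimes H$.

Every nondecreasing map $\alpha:[l]\to[m]$ induces an equivariant homomorphism
$$\alpha_*:B_l\to B_m,\qquad \alpha_*u_j=u_{\alpha(j)}.$$
Indeed, $\alpha$ is a composite of maps of the following three kinds.

- The injection omitting $0$ induces $b\mapsto1\otimes b$.
- The injection omitting $i\ge1$ induces $\Delta$ on leg $i$.
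- The surjection identifying $i-1$ and $i$ induces $\varepsilon$ on leg $i$.

The formula $\alpha_*u_j=u_{\alpha(j)}$ determines $\alpha_*$, so the construction is functorial.

Let
$$K_m=\{h\in[0,1]^{m+1}:\max_jh_j=1\}.$$
This is the space of moduli of coordinates on the non-round sphere of [HNPSZ]. For $h\in K_m$ and $\theta\in[0,1)$, define the nonempty *level set*
$$\sigma_h(\theta)=\{j\in[m]:h_j>\theta\}.$$
For nondecreasing $\alpha:[l]\to[m]$ and $h\in K_l$, define $\alpha h\in K_m$ by $(\alpha h)_j=\max\{h_i:\alpha(i)=j\}$, where $\max\emptyset=0$. Then
$$\sigma_{\alpha h}(\theta)=\alpha(\sigma_h(\theta)).\tag{3.1}$$

An *interval* will always mean a set $J=[a,b)$ with $0\le a\le b\le1$. Its length is $|J|$. For $h,h'\in K_m$, write $h\sim_\eta h'$ if $\sigma_h=\sigma_{h'}$ outside a single interval of length at most $\eta$.

**Definition 3.1.** Let $\mathcal E$ consist of the uniformly bounded families $f=(f_m:K_m\to B_m)_{m\ge0}$ such that

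- **(E1)** $f_m(\alpha h)=\alpha_*f_l(h)$ for all nondecreasing $\alpha:[l]\to[m]$ and all $h\in K_l$;
- **(E2)** $\sup\{\|f_m(h)-f_m(h')\|:m\ge0,\ h\sim_\eta h'\}\to0$ as $\eta\to0$.

This is a unital C\*-subalgebra of $\prod_m\prod_{h\in K_m}B_m$, so it is residually finite-dimensional.

For $\omega\in H^*$, apply $(\mathrm{id}\otimes\omega)\Delta$ to the last leg. This operation has norm at most $\|\omega\|$ on every $B_m$ and commutes with every $\alpha_*$, so it preserves $\mathcal E$. Since $\dim H<\infty$, the actions on the $B_m$ therefore define an action $\delta:\mathcal E\to\mathcal E\otimes H$.

**Proposition 3.2.** *The algebra $\mathcal E$ is contractible.*

*Proof.* We adapt the usual contraction of the simplicial model of $EG$ [S], which adds a last vertex. For $(s,t)\in K_1$ and $h\in K_m$, put
$$c_{s,t}(h)=(\min(h_0,s),\dots,\min(h_m,s),t)\in K_{m+1}.$$
Let $p:B_{m+1}\to B_m$ apply $\varepsilon$ to the last leg, and define
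$$(\gamma_{s,t}f)_m(h)=p\big(f_{m+1}(c_{s,t}(h))\big).$$

Extend a nondecreasing $\alpha:[l]\to[m]$ to $\hat\alpha:[l+1]\to[m+1]$ by $\hat\alpha(l+1)=m+1$. Then $c_{s,t}(\alpha h)=\hat\alpha c_{s,t}(h)$. Also $p\hat\alpha_*=\alpha_*p$, as one checks on the $u_j$. Hence $\gamma_{s,t}f$ satisfies (E1).

The level set of $c_{s,t}(h)$ at $\theta$ is the union of $\sigma_h(\theta)$, included when $\theta<s$, and $\{m+1\}$, included when $\theta<t$. So $c_{s,t}$ preserves $\sim_\eta$, and $\gamma_{s,t}f$ satisfies (E2). Thus $\gamma_{s,t}$ is an endomorphism of $\mathcal E$.

Changing one of $s,t$ by at most $\eta$ changes these level sets only on an interval of length at most $\eta$. By (E2), $\gamma_{s,t}$ is point-norm continuous along the arc $K_1$.

Finally, (E1) gives $f_{m+1}(h,0)=(\mathrm{id}\otimes\Delta)f_m(h)$, so $\gamma_{1,0}=\mathrm{id}$. It also gives $f_{m+1}(0,\dots,0,1)=1^{\otimes(m+1)}\otimes f_0(1)$, so $\gamma_{0,1}f=\varepsilon(f_0(1))1$. ∎

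## 4. Matrix Brownian paths

This section does not involve $H$. We use two standard results.

**Gaussian concentration** [BLM, Theorem 5.6]. If $g$ is a standard real Gaussian vector and $F$ is $\ell$-Lipschitz, then $\mathbb P(F(g)>\mathbb EF(g)+r)\le e^{-r^2/(2\ell^2)}$.

**Extreme singular values** [DS, Theorem II.13]. Consider a real $a\times b$ matrix, $b\le a$, with independent $N(0,1/a)$ entries. Each of the events $s_{\max}>1+\sqrt{b/a}+r$ and $s_{\min}<1-\sqrt{b/a}-r$ has probability at most $e^{-ar^2/2}$.

Let $d\ge2048$. Throughout, $G$ is a $dN\times N$ matrix of independent circular complex Gaussians with $\mathbb E|G_{ij}|^2=1/(dN)$. We can write $G$ as a real $dN\times2N$ matrix of the above kind composed with the isometry $\xi\mapsto(\xi,i\xi)/\sqrt2$. Since $\sqrt{2/d}\le1/32$, the choices $r=1/50$ and $r=l+1$ give
$$\mathbb P\big(\|G^*G-1\|>\tfrac18\big)\le2e^{-dN/5000},\qquad
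\mathbb P(\|G\|>l+3)\le e^{-dN(l+1)^2/2}\quad(l\ge0).\tag{4.1}$$

### The soft edge

We track spectra by the barrier of Batson, Spielman and Srivastava [BSS], viewed as a soft spectral edge as in Srivastava and Vershynin [SV]. Let $\operatorname{tr}$ be the normalized trace. For a Hermitian matrix $S$ and $k\ge1$, let $\beta_k(S)$ be the unique $\lambda>\lambda_{\max}(S)$ with
$$\operatorname{tr}\big((\lambda-S)^{-1}\big)=k.$$
The following properties follow directly from the definition.

- **(B1)** $\lambda_{\max}(S)<\beta_k(S)\le\lambda_{\max}(S)+1/k$.
- **(B2)** $\beta_k$ is monotone and $\beta_k(S+c)=\beta_k(S)+c$ for real $c$. Hence it is 1-Lipschitz for the operator norm.
- **(B3)** $\beta_k$ is unitarily invariant, and $\beta_k(S\oplus S')\le\max(\beta_k(S),\beta_k(S'))$.

The point of the next lemma is that a Gaussian perturbation of size $\sqrt t$ raises the soft edge by only $O(t)$ on average.

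**Lemma 4.1.** *Let $z\in M_{dN\times N}$ with $\|z\|\le2$, and put $T=z^*G+G^*z$. For Hermitian $S\in M_N$, $t\in[0,1]$ and $r>0$,*
$$\mathbb P\Big(\beta_k(S+\sqrt t\,T)>\beta_k(S)+\frac{32kt}{d}+r\Big)\le e^{-dNr^2/16}.$$

*Proof.* Write $T=\sum_ig_iT_i$ with $T_i$ Hermitian and $g=(g_i)$ a standard real Gaussian vector. Put $v=8/d$. For every positive $R\in M_N$,
$$\sum_iT_iRT_i=\mathbb E(TRT)=\frac1d\big(\operatorname{tr}(R)z^*z+\operatorname{tr}(Rz^*z)1\big)\le v\operatorname{tr}(R)1.\tag{4.2}$$
Taking $R=\xi\xi^*$ for a unit vector $\xi$ gives $\sum_i\langle\xi,T_i\xi\rangle^2\le v/N$. By convexity,
$$\sum_i\omega(T_i)^2\le v/N\quad\text{for every state }\omega\text{ on }M_N.\tag{4.3}$$

Let $F(y)=\beta_k(S+\sum_iy_iT_i)$. This is smooth by the implicit function theorem. Put
$$R=\Big(F(y)-S-\sum_iy_iT_i\Big)^{-1},\qquad D_i=(\partial_iF)1-T_i.$$
Then $R>0$ and $\operatorname{tr}R=k$, so $\|R\|\le Nk$. Also $\partial_iR=-RD_iR$. Differentiating $\operatorname{tr}R=k$ once and twice gives
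$$\partial_iF=\frac{\operatorname{tr}(RT_iR)}{\operatorname{tr}(R^2)},\qquad
\partial_i^2F=\frac{2\operatorname{tr}(RD_iRD_iR)}{\operatorname{tr}(R^2)}\ge0.$$
By (4.3), $|\nabla F|^2\le v/N$. Together with (4.2), this gives
$$\sum_iD_iRD_i\le2|\nabla F|^2R+2\sum_iT_iRT_i\le4vk.$$
Hence $\sum_i\partial_i^2F\le8vk$. Gaussian integration by parts now yields
$$\mathbb EF(\sqrt t\,g)=F(0)+\frac12\int_0^t\mathbb E\sum_i(\partial_i^2F)(\sqrt s\,g)\,ds\le F(0)+4vkt.$$
The function $g\mapsto F(\sqrt t\,g)$ is $\sqrt{v/N}$-Lipschitz, so Gaussian concentration finishes the proof. ∎

### Choosing a path

Fix the constants
$$C=2\sum_{l\ge0}(l+3)2^{-l/4},\qquad r_m=\frac1{400(m+1)^2},\qquad L_m=\big\lceil(2^{m+1}C/r_m)^4\big\rceil.$$
Note that $25\sum_{m\ge0}r_m=\pi^2/96<1/8$. For a path $W$ on $[0,1]$ and $J=[a,b)$, write $W(J)=W(b)-W(a)$.

**Lemma 4.2.** *There is an absolute integer $d\ge2048$ with the following property. Let $m\ge0$ and $N\ge2^m$. Let $\mathcal Z\subset M_{dN\times N}$ consist of matrices of norm at most $2$, and suppose it contains an $r_m$-net with at most $(m+1)L_m^{m+2}$ points. Then there is a path $W:[0,1]\to M_{dN\times N}$ such that:*

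- **(W1)** *$\|W(J)\|\le C|J|^{1/4}$ for every interval $J$.*
- **(W2)** *For every $z\in\mathcal Z$, every interval $J$, every integer $k$ with $8\le k\le m+8$, and both signs, the matrix $x=z+W(J)$ satisfies*
$$\beta_k\big(\pm(x^*x-|J|)\big)\le\beta_k(\pm z^*z)+\frac{k|J|}{32}+25r_m.$$

*Proof.* Write $r=r_m$ and $L=L_m$. Let $W$ be a matrix Brownian motion, normalized so that $W(J)$ has the law of $|J|^{1/2}G$. Call $J$ a *grid interval* if its endpoints lie in $L^{-1}\mathbb Z$. Consider three events.

(a) For every $l\ge0$, every dyadic interval $I$ of length $2^{-l}$ satisfies $\|W(I)\|\le(l+3)2^{-l/2}$.

(b) Every grid interval satisfies $\big\|W(J)^*W(J)-|J|\big\|\le|J|/8$.

(c) For every grid interval $J$, every $z$ in the net, every admissible $k$, and both signs,
$$\beta_k\big(\pm(z^*z+z^*W(J)+W(J)^*z)\big)\le\beta_k(\pm z^*z)+\frac{32k|J|}{d}+r.$$

By (4.1), Lemma 4.1 and the symmetry of $G$, their failure probabilities are at most
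$$2e^{-dN/2},\qquad2(L+1)^2e^{-dN/5000},\qquad2(m+1)^2(L+1)^{m+4}e^{-dNr^2/16}.$$
The sum is at most
$$6(m+1)^2(L_m+1)^{m+4}\exp(-d\,2^mr_m^2/16).$$
The logarithm of the prefactor is $O((m+1)^2)$, and $r_m^2$ is a constant multiple of $(m+1)^{-4}$. Since $\sup_m(m+1)^6/2^m<\infty$, a single $d$ makes this bound less than $1$ for all $m$. Fix a continuous sample path satisfying (a)–(c).

Up to endpoints, an interval $J$ is a disjoint union of dyadic intervals with at most two of each length. Thus (a) and continuity give
$$\|W(J)\|\le2\sum_{2^{-l}\le|J|}(l+3)2^{-l/2}\le C|J|^{1/4}.$$
This is (W1).

We have $1/8+32k/d\le k/32$. So (b), (c) and (B2) prove (W2) for grid intervals and net points, with error $r$ in place of $25r$.

For general $z$ and $J$, choose a net point $z'$ within $r$ of $z$. Round the endpoints of $J$ down to obtain a grid interval $J'$, and put $x'=z'+W(J')$. By (W1), $\|W(J)-W(J')\|\le2CL^{-1/4}\le r$. Hence $\|x-x'\|\le2r$, and (b) gives $\|x\|,\|x'\|\le4$. It follows that
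$$\|x^*x-x'^*x'\|\le16r,\qquad\|z^*z-z'^*z'\|\le4r.$$
The lengths of $J$ and $J'$ differ by at most $1/L$, and both $1/L$ and $k/(32L)$ are at most $r$. By (B2), the total error is at most $r+16r+4r+2r<25r$. ∎

## 5. Freeness

**Theorem 5.1.** *If the counit is the only character of the finite quantum group $H$, then the action on $\mathcal E$ is free.*

Fix $d$ as in Lemma 4.2. Fix a unitary corepresentation $U\in M_n(H)$ whose entries span $H$, such as the direct sum of all irreducible ones. We construct a covariant $X\in M_{dn\times n}(\mathcal E)$ with $X^*X\ge1/2$.

A matrix $X\in M_{dn\times n}(B_m)$ is covariant if and only if
$$X=(x\otimes1)\,u_m(U)\quad\text{for some }x\in M_{dn\times n}(H^{\otimes m}).\tag{5.1}$$
For the forward implication, apply $\varepsilon$ to leg $m+1$ of the covariance identity. The converse is immediate. The maps $\alpha_*$ preserve covariance because they are equivariant.

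### Step 1. Integration along level sets

Choose representatives of the irreducible representations of the C\*-algebra $H$ other than $\varepsilon$. By hypothesis, each has dimension at least $2$.

A *word of length $m$* is a tensor product $\pi=\pi_1\otimes\dots\otimes\pi_m$ of these representatives, regarded as a representation of $H^{\otimes m}$. We include the empty word, of dimension $1$. Then
$$N_\pi:=n\dim\pi\ge2^m.\tag{5.2}$$
This is the only use of the hypothesis.

In Step 2 we will choose, for each word $\pi$, a path $W_\pi:[0,1]\to M_{dN_\pi\times N_\pi}$ satisfying (W1). We first describe what is built from such paths. Everything at level $m$ uses only words of length at most $m$.

An irreducible representation $\rho$ of $H^{\otimes m}$ is a tensor product of chosen representatives and copies of $\varepsilon$. Deleting the copies of $\varepsilon$ gives a word $\bar\rho$ acting on the same space. Define $w_m(t)\in M_{dn\times n}(H^{\otimes m})$ and the covariant path $Y_m$ by
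$$\rho(w_m(t))=W_{\bar\rho}(t)\ \text{ for all }\rho,\qquad Y_m(t)=(w_m(t)\otimes1)\,u_m(U).$$
Applying $\varepsilon$ to any of the first $m$ legs sends $Y_m$ to $Y_{m-1}$. Therefore $\alpha_*Y_l=Y_m$ for every nondecreasing surjection $\alpha:[l]\to[m]$.

For nonempty $\sigma\subset[m]$, let $\iota_\sigma:[|\sigma|-1]\to[m]$ be the increasing injection with image $\sigma$. Put $Y_\sigma=(\iota_\sigma)_*Y_{|\sigma|-1}$. Factoring $\alpha\iota_\sigma$ as a surjection followed by an injection shows that
$$\alpha_*Y_\sigma=Y_{\alpha(\sigma)}\tag{5.3}$$
for every nondecreasing $\alpha$.

For $h\in K_m$, the set of $\theta$ with $\sigma_h(\theta)=\sigma$ is the possibly empty interval
$$J_\sigma(h)=\{\theta:\max_{j\notin\sigma}h_j\le\theta<\min_{j\in\sigma}h_j\}.$$
Define the covariant matrix
$$X_m(h;J)=\sum_{\emptyset\ne\sigma\subset[m]}Y_\sigma\big(J\cap J_\sigma(h)\big)\in M_{dn\times n}(B_m).$$
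It has four properties.

- **(X1)** It is additive under subdivision of $J$, and depends on $h$ only through $\sigma_h|_J$.
- **(X2)** $\alpha_*X_l(h;J)=X_m(\alpha h;J)$ for nondecreasing $\alpha:[l]\to[m]$.
- **(X3)** $\|X_m(h;J)\|\le2^{m+1}C|J|^{1/4}$.
- **(X4)** If each coordinate of $h$ and each endpoint of $J$ changes by at most $\eta$, then $X_m(h;J)$ changes by at most $2^{m+2}C\eta^{1/4}$.

Property (X1) is immediate. By (3.1), $J_\tau(\alpha h)$ is the disjoint union of the $J_\sigma(h)$ with $\alpha(\sigma)=\tau$, so (X2) follows from (5.3). Each $Y_\sigma$ satisfies the bound (W1), which gives (X3).

For (X4), let $J=[a,b)$. The term indexed by $\sigma$ is $Y_\sigma(\max(a',b'))-Y_\sigma(a')$, where
$$a'=\max\big(a,\max_{j\notin\sigma}h_j\big),\qquad b'=\min\big(b,\min_{j\in\sigma}h_j\big).$$
Both arguments move by at most $\eta$, so this term changes by at most $2C\eta^{1/4}$.

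### Step 2. Choosing the paths

Put
$$S_m(h;J)=X_m(h;J)^*X_m(h;J)-|J|\in M_n(B_m).$$
For $k\ge8$ and $0<\eta\le1$, define
$$e_m(k,\eta)=\sup\Big\{\beta_k\big(\pm\psi(S_m(h;J))\big)-\frac{k|J|}{32}\Big\}.$$
The supremum runs over $h\in K_m$, intervals with $|J|\le\eta$, both signs, and all finite-dimensional unital representations $\psi$ of $B_m$. Put $e_{-1}(k,\eta)=1/k$.

We choose the paths by induction on the length $m$ so that
$$e_m(k,\eta)\le e_{m-1}(k,\eta)+25r_m\quad\text{for all }\eta\text{ and all integers }8\le k\le m+8.\tag{5.4}$$
Once (5.4) holds through level $m$, we have $e_m(8,1)\le1/8+1/8$. By (B1),
$$\|S_m(h;J)\|\le\tfrac12,\qquad\text{and hence}\qquad\|X_m(h;J)\|\le2.\tag{5.5}$$

*The choice.* For the empty word take $\mathcal Z_\pi=\{0\}$. For a word $\pi$ of length $m\ge1$, let $\mathcal Z_\pi$ consist of all matrices
$$(\pi\otimes\varepsilon)\big(\alpha_*X_{m-1}(h;J)\big),$$
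where $\alpha:[m-1]\to[m]$ is an increasing injection, $h\in K_{m-1}$, and $J$ is an interval. This set depends only on paths already chosen. By (5.5) at level $m-1$, its elements have norm at most $2$.

There are $m+1$ choices of $\alpha$. The remaining parameters, namely $h$ and the endpoints of $J$, lie in $[0,1]^{m+2}$. Divide this cube into cubes of side $1/L_m$, and choose an admissible parameter from each small cube that contains one. By (X4) and the inequality $2^{m+1}CL_m^{-1/4}\le r_m$, this gives an $r_m$-net in $\mathcal Z_\pi$ with at most $(m+1)L_m^{m+2}$ points.

In view of (5.2), Lemma 4.2 applies. Let $W_\pi$ be the path it provides.

*Proof of (5.4).* By (B3), it suffices to consider irreducible $\psi=\rho\otimes\tau$, with $\tau$ acting on the last leg. By (5.1), the matrix $(\rho\otimes\tau)(S_m(h;J))$ is unitarily equivalent to a direct sum of copies of $(\rho\otimes\varepsilon)(S_m(h;J))$. So we may assume $\tau=\varepsilon$.

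Suppose first that some factor of $\rho$ is $\varepsilon$. Then $\psi$ factors through $\alpha_*$ for a surjection $\alpha:[m]\to[m-1]$. By (X2), $\alpha_*S_m(h;J)=S_{m-1}(\alpha h;J)$. The corresponding term of the supremum is therefore at most $e_{m-1}(k,\eta)$.

Otherwise $\rho=\pi$ is a word of length $m$. If $m=0$, the required bound is (W2) with $z=0$, since $\beta_k(0)=1/k$.

If $m\ge1$, let $h_i$ be a smallest coordinate of $h$, and put
$$J_0=J\cap[0,h_i),\qquad J_1=J\cap[h_i,1).$$
Let $h'\in K_{m-1}$ be obtained by deleting $h_i$, and let $\alpha$ be the injection omitting $i$. We have $\sigma_h=[m]$ on $J_0$ and $\sigma_h=\sigma_{\alpha h'}$ on $J_1$. By (X1) and (X2),
$$x:=\psi(X_m(h;J))=W_\pi(J_0)+z,\qquad z=\psi\alpha_*(X_{m-1}(h';J_1))\in\mathcal Z_\pi.$$
Apply (W2) to $z$ and $J_0$, and subtract $\pm|J_1|$ from both sides using (B2). This gives
$$\beta_k\big(\pm(x^*x-|J|)\big)\le\beta_k\big(\pm(z^*z-|J_1|)\big)+\frac{k|J_0|}{32}+25r_m.$$
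Now $z^*z-|J_1|=\psi\alpha_*(S_{m-1}(h';J_1))$, and $\psi\alpha_*$ is a unital representation of $B_{m-1}$. So the first term on the right is at most $e_{m-1}(k,\eta)+k|J_1|/32$. This proves (5.4) and completes the induction.

### Step 3. Uniform continuity

We claim that
$$\Omega(\eta):=\sup\{\|X_m(h;J)\|:m\ge0,\ h\in K_m,\ |J|\le\eta\}\longrightarrow0\quad\text{as }\eta\to0.\tag{5.6}$$
Fix $q\ge0$ and put $k=q+8$. For $m\le q$, (X3) and (B1) give
$$e_m(k,\eta)\le4^{q+1}C^2\sqrt\eta+\eta+1/k.$$
For every $m>q$, inequality (5.4) applies with this same $k$. Using (B1) once more, we obtain
$$\Omega(\eta)^2\le4^{q+1}C^2\sqrt\eta+2\eta+\frac{k\eta}{32}+\frac1k+25\sum_{j>q}r_j.$$
Letting $\eta\to0$ and then $q\to\infty$ proves (5.6).

### Step 4. Conclusion

Put $X_m(h)=X_m(h;[0,1))$. The family $X=(X_m)$ is bounded by (5.5), and its entries satisfy (E1) by (X2).

Suppose $\sigma_h=\sigma_{h'}$ outside an interval $J$ with $|J|\le\eta$. By (X1),
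$$\|X_m(h)-X_m(h')\|=\|X_m(h;J)-X_m(h';J)\|\le2\Omega(\eta).$$
So the entries satisfy (E2), and $X\in M_{dn\times n}(\mathcal E)$.

The matrix $X$ is covariant, and $\|X^*X-1\|\le1/2$ by (5.5). Lemma 2.1(b) now proves Theorem 5.1. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.*

(1)⇒(2). Parametrize the contraction of Proposition 3.2 as $(\gamma_t)_{t\in[0,1]}$. Let $A$ be the smallest unital C\*-subalgebra of $\mathcal E$ that contains the entries of $X$ and is invariant under

- the maps $\gamma_t$ for rational $t$, and
- the maps $(\mathrm{id}\otimes\omega)\delta$ for $\omega$ in a basis of $H^*$.

This is a countable family of bounded maps, so $A$ is separable. It is residually finite-dimensional as a subalgebra of $\mathcal E$. By continuity it is invariant under every $\gamma_t$, so it is contractible. Finally $\delta(A)\subset A\otimes H$, and the restricted action is free by Lemma 2.1(b).

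(2)⇒(3). Write $\mathcal JA=A\circledast H$. An equivariant homomorphism $\psi$ induces the equivariant homomorphism $\mathcal J\psi:f\mapsto(\psi\otimes\mathrm{id})\circ f$. This functor preserves injectivity and separability. Take $\varphi:A\to\mathcal JA$ from Lemma 2.1(a), and form the equivariant inductive limit
$$A_\infty=\varinjlim\big(A\xrightarrow{\varphi}\mathcal JA\xrightarrow{\mathcal J\varphi}\mathcal J^2A\to\cdots\big).$$
The action on $A_\infty$ is free, since $1\otimes H$ already lies in the closed span of $(A\otimes1)\delta(A)$.

Every element of $\mathcal JA_\infty$ has the form
$$t\mapsto t\,\delta(a)+(1-t)(1\otimes b)+f(t),$$
with $a\in A_\infty$, $b\in H$ and $f\in C_0((0,1),A_\infty\otimes H)$. Approximating $a$ and $f$ shows that the images of the algebras $\mathcal J(\mathcal J^lA)$ have dense union in $\mathcal JA_\infty$. These algebras form the original inductive system with its first term removed. Hence $\mathcal JA_\infty\cong A_\infty$ equivariantly.

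(3)⇒(4) is trivial.

(4)⇒(1). The characters of $H$ form a finite group under convolution. A character other than the counit would thus have finite order, and [DHN, Theorem 2.2] would contradict (4). ∎

*Proof of Corollary B.* Let the finite perfect subgroups $\Gamma_i$ generate $\Gamma$. The counit is the only character of $C^*(\Gamma_i)$. By Theorem A, $C^*(\Gamma_i)$ acts freely on a contractible algebra $A_i$.

Let $A$ be the full unital free product of the $A_i$. The contractions of the $A_i$ combine to a contraction of $A$. The actions combine to a coassociative homomorphism $\delta:A\to A\otimes C^*(\Gamma)$ with $(\mathrm{id}\otimes\varepsilon)\delta=\mathrm{id}$. Homogeneous elements span a dense subspace of $A$, so $\delta$ is an action.

Consider the set of $g\in\Gamma$ for which $1\otimes g$ lies in the closed span of $(A\otimes1)\delta(A)$. It contains every $\Gamma_i$. It is closed under multiplication, because $1\otimes g$ commutes with $A\otimes1$. Hence it equals $\Gamma$, and the action is free. Lemma 2.1(a) shows that type I fails.

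For $n\ge5$, embed $A_5$ in $SL_n(\mathbb Z)$ by permutation matrices. Modulo its normal closure, the elementary matrices $e_{14}$ and $e_{24}$ are equal. In that quotient,
$$e_{14}=[e_{12},e_{24}]=[e_{12},e_{14}]=1.$$
The conjugates of $e_{14}$ generate $SL_n(\mathbb Z)$. Therefore so do the conjugates of $A_5$. ∎

## 7. Proof of Theorem C

Let $H\ne\mathbb C$ be generated as a C\*-algebra by the entries of a unitary corepresentation $U\in M_n(H)$. Let $H$ act freely on $A$, let $\chi$ be a character of $A$, and suppose that $\varphi:H\to A\circledast H$ is equivariant.

Evaluating at $1$ and applying $\chi\circ\delta^{-1}$ gives a character of $H$. Consequently the counit is defined on $H$, and the characters form a compact group under convolution [DHN, §2.1]. The map $\mu\mapsto\mu(U)$ identifies this group with a closed subgroup of the unitary group of $\mathbb C^n$.

**Claim.** *$H$ has a character other than $\varepsilon$.*

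Put $\psi_t=(\mathrm{id}\otimes\varepsilon)\circ\mathrm{ev}_t\circ\varphi:H\to A$. The homomorphism $\psi_0$ is scalar-valued, so we may assume $\psi_0(U)=1$. The homomorphism $\psi_1=\delta^{-1}\circ\mathrm{ev}_1\circ\varphi$ is equivariant, so $\psi_1(U)$ is covariant. Since $U\ne1$, this forces $\psi_1(U)\ne1$.

By continuity, for every large $j$ there is $t_j$ such that the unitary $V_j=\psi_{t_j}(U)$ satisfies $\|V_j-1\|=1/j$. Some entry of $V_j-1$ has norm at least $1/(nj)$. Hence there is a state $\omega_j$ on $A$ such that $\Lambda_j=j\,\omega_j(V_j-1)\in M_n$ satisfies
$$\frac1{2n}\le\|\Lambda_j\|\le1.$$
The identity $(V_j-1)+(V_j-1)^*=-(V_j-1)^*(V_j-1)$ gives $\|\Lambda_j+\Lambda_j^*\|\le1/j$. Along a subsequence, $\Lambda_j$ therefore converges to a skew-adjoint matrix $\Lambda$ with $0<\|\Lambda\|\le1$.

Let $\mu_j$ be the $j$-th convolution power of the state $\omega_j\circ\psi_{t_j}$. Along the subsequence,
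$$\mu_j(U)=(1+\Lambda_j/j)^j\longrightarrow e^\Lambda\ne1.$$
A weak\* cluster point $\mu$ is a state on $H$ for which $\mu(U)=e^\Lambda$ is unitary. Thus
$$\sum_{a,b}|\mu(U_{ab})|^2=n=\sum_{a,b}\mu(U_{ab}^*U_{ab})=\sum_{a,b}\mu(U_{ab}U_{ab}^*).$$
Equality holds in each Cauchy–Schwarz inequality, so every $U_{ab}$ lies in the multiplicative domain of $\mu$. These elements generate $H$. Hence $\mu$ is a character different from $\varepsilon$, which proves the claim.

The character group is now a nontrivial compact Lie group, so it has a nontrivial element of finite order. But $\varphi\circ(\chi\otimes\mathrm{id})\circ\delta$ is an equivariant homomorphism $A\to A\circledast H$. This contradicts [DHN, Theorem 2.2].

Finally, a contractible $H$ would have a character and, by Lemma 2.1(a), an equivariant homomorphism $H\to H\circledast H$. The case $A=H$ excludes this. ∎

## References

[BDH] P. F. Baum, L. Dąbrowski, P. M. Hajac, *Noncommutative Borsuk–Ulam-type conjectures*, Banach Center Publ. 106 (2015); arXiv:1502.05756.

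[BLM] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[BSS] J. Batson, D. A. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).

[CD] A. Chirvasitu, A. Dąbrowski, *Nullhomotopic equivariant shifts and Borsuk–Ulam-compatible compact abelian groups*, arXiv:2610.10111.

[CP1] A. Chirvasitu, B. Passer, *Compact group actions on topological and noncommutative joins*, arXiv:1604.02173.

[CP2] A. Chirvasitu, B. Passer, *Invariants in noncommutative dynamics*, arXiv:1804.01434.

[DHN] L. Dąbrowski, P. M. Hajac, S. Neshveyev, *Noncommutative Borsuk–Ulam-type conjectures revisited*, arXiv:1611.04130.

[DS] K. R. Davidson, S. J. Szarek, *Local operator theory, random matrices and Banach spaces*, in Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001.

[GHTW] E. Gardella, P. M. Hajac, M. Tobolski, J. Wu, *The local-triviality dimension of actions of compact quantum groups*, arXiv:1801.00767.

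[HNPSZ] P. M. Hajac, R. Nest, D. Pask, A. Sims, B. Zieliński, *The K-theory of twisted multipullback quantum odd spheres and complex projective spaces*, J. Noncommut. Geom. 12 (2018).

[P] B. Passer, *Free actions on C\*-algebra suspensions and joins by finite cyclic groups*, arXiv:1510.04100.

[S] G. Segal, *Classifying spaces and spectral sequences*, Publ. Math. IHÉS 34 (1968).

[SV] N. Srivastava, R. Vershynin, *Covariance estimation for distributions with $2+\varepsilon$ moments*, Ann. Probab. 41 (2013).
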